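# Quantum Unique Ergodicity for Random Covers of Hyperbolic Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Laplace eigenfunctions of a uniformly random degree $n$ cover of a closed hyperbolic surface. The known equidistribution theorems in this limit concern most eigenfunctions. We show that, with probability tending to one, the mass of *every* new eigenfunction with eigenvalue at most $n^c$ is equidistributed over the base surface, pointwise and with relative error $n^{-c}$. This proves quantum unique ergodicity in the level aspect for random covers. We also obtain the decay of off-diagonal matrix elements and Berry's formula for the two-point function. The main step is an operator norm analogue, on the hyperbolic plane, of the $\sqrt\eta$ gain for traceless observables that Cipolloni, Erdős and Schröder found for Wigner matrices. The strong convergence theorem of Magee, Puder and van Handel then carries it to the covers.

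## 1. Introduction

Laplace eigenfunctions of a closed hyperbolic surface $X$ are expected to spread evenly, because the geodesic flow is chaotic. At high energy this is known for a density one subsequence. The Quantum Unique Ergodicity (QUE) conjecture of Rudnick and Sarnak [RS] asserts that there are no exceptions. Lindenstrauss [Li] proved it for Hecke eigenfunctions; see [No] for a recent survey.

What happens when the surface grows? In the *level aspect* one takes covers $\mathrm{pr}\colon X_n\to X$ of degree $n\to\infty$ and a normalised eigenfunction $\phi$ on $X_n$ that is orthogonal to all functions lifted from $X$. The problem is to show that the push-forward of $|\phi|^2$ tends to the uniform measure on $X$. We solve it for uniformly random covers. We prove that

$$\sum_{\tilde z\in \mathrm{pr}^{-1}(z)}|\phi(\tilde z)|^2=\frac{1+O(n^{-c})}{|X|}\tag{1.1}$$

simultaneously for all $z\in X$ and all such $\phi$ with eigenvalue at most $n^c$.

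This form of QUE was conjectured by Kowalski, Michel and VanderKam [KMV] for holomorphic newforms on congruence covers. Their conjecture was proved by Nelson [N1] and by Nelson, Pitale and Saha [NPS]; see [N2] for high prime power levels on compact quotients. These proofs depend on Hecke operators. Without them, the available results are quantum ergodicity and quantum mixing theorems [LS, ABL, Hi, HLMSU], which follow the work [AL] on graphs. They bound averages over a spectral window and therefore allow exceptional eigenfunctions.

The form of our main estimate is modelled on the work of Cipolloni, Erdős and Schröder on Wigner matrices [CES1, CES2]. They split an observable into its tracial and traceless parts. In a product with resolvents at distance $\eta$ from the spectrum, each traceless factor is smaller than the identity by a factor $\sqrt\eta$, and this gain yields QUE. We likewise write a function $a$ on $X$ as

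$$a=\langle a\rangle+\mathring a,\qquad \langle a\rangle:=\frac1{|X|}\int_X a,\tag{1.2}$$

and show that $\mathring a$ has size $\sqrt\eta$ on a spectral window of width $\eta$.

For Wigner matrices the gain is proved for traces, so $\eta$ must be taken almost down to the eigenvalue spacing to see one eigenvector. That scale is not accessible on random surfaces. We prove the gain in *operator norm*, so that any small window controls each eigenfunction in it.

The mechanism is easiest to see on the upper half-plane, where $\Delta=-y^2(\partial_x^2+\partial_y^2)$. The commutator

$$[\Delta,\,y\partial_y]=2(y\partial_x)^2$$

has a sign. Hence a unit vector $f$ in a window of width $\eta$ around a fixed energy satisfies $\|y\partial_xf\|\lesssim\sqrt\eta$. The field $y\partial_x$ moves points along horocycles at unit speed. Thus $|f|^2$, lifted along the vertical direction and projected to the unit tangent bundle of $X$, is almost invariant under the horocycle flow. That flow is uniquely ergodic [Fu], so $|f|^2$ is almost equidistributed. We then express this fact as the positivity of an operator of finite range, a property which strong convergence preserves.

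Several ingredients have precedents. Positive commutators are a classical tool in scattering theory [Mo, FH]. Unique ergodicity gives QUE in [MR] and, for the horocycle flow, in [CL]; in those works the uniquely ergodic system is the classical dynamics itself. Strong convergence was used for spectral gaps of covers in [BC, HM], and for averaged mixing statements on graphs in [BLS]. Our discretisation in Section 4 follows the method of [HM] and its quantitative form in [HMT].

Section 2 contains the results. In Section 3 we prove the deterministic estimate on the hyperbolic plane, which is the central step. Section 4 transfers it to random covers, and Section 5 deduces QUE. Two corollaries are proved in Appendix A.

### Notations and conventions

We write $[n]=\{1,\dots,n\}$, and $f\lesssim g$ if $f\le Cg$. Constants may depend on $X$ and on the range $R$ introduced below, but not on $n$ or the energy. The normalised mean of a function $a$ is $\langle a\rangle$, and $\mathring a:=a-\langle a\rangle$. Inner products are linear in the second argument, and $\|\cdot\|$ is the Hilbert space or operator norm.

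## 2. Main results

Let $\mathbb H$ be the hyperbolic plane and $G=\mathrm{PSL}_2(\mathbb R)$.

**Assumption 2.1.** The surface $X=\Gamma\backslash\mathbb H$ is closed, connected and orientable, of area $|X|$. The cover $X_n=\Gamma\backslash(\mathbb H\times[n])$ is defined by a uniformly random $\sigma\in\mathrm{Hom}(\Gamma,S_n)$.

Fix a Dirichlet polygon $F$ for $\Gamma$. For a unitary representation $\pi$ of $\Gamma$ on a space $V$ with inner product $(\cdot,\cdot)$, let $L^2_\pi$ be the space of functions $u\colon\mathbb H\to V$ with

$$u(\gamma z)=\pi(\gamma)u(z),\qquad \|u\|^2:=\int_F|u|^2<\infty .$$

For the regular representation $\pi_\infty$, unfolding identifies this space with $L^2(\mathbb H)$.

A function on $X_n$ is an equivariant function $u=(u_1,\dots,u_n)\colon\mathbb H\to\mathbb C^n$. It is called *new* if $\sum_iu_i=0$. The new functions form $L^2_{\pi_n}$, where $\pi_n$ is the permutation representation restricted to vectors of sum zero.

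Let $\omega_\lambda(t)$ be the spherical function, that is, the radial solution of $\Delta f=\lambda f$ on $\mathbb H$ with $\omega_\lambda(0)=1$.

### 2.1. QUE for eigenfunctions

**Theorem 2.2 (QUE in the level aspect).** *For every $R\ge1$ there is $c\in(0,1)$ such that, for large $n$, the following holds with probability at least $1-n^{-1/2}$. For all normalised new eigenfunctions $\phi,\psi$ of $X_n$ with eigenvalues $\lambda,\lambda'\le n^c$, and all $z,z'\in\mathbb H$ at distance $t\le R$,*

$$\Big|\,|X|\,\big(\phi(z),\psi(z')\big)-\langle\phi,\psi\rangle\,\omega_\lambda(t)\Big|\le n^{-c}.\tag{2.1}$$

*In particular, for all $a\in L^1(X)$,*

$$\big|\langle\phi,(a\circ\mathrm{pr})\psi\rangle-\langle a\rangle\langle\phi,\psi\rangle\big|\le n^{-c}\langle|a|\rangle.\tag{2.2}$$

No choice of eigenbasis is involved, and (2.2) applies to arbitrarily small subsets of $X$. For $\phi=\psi$, formula (2.1) says that the two-point function averaged over the sheets is that of the isotropic random wave. This is the covariance predicted by Berry [Be]; see [ABL] for his conjecture in the large volume limit.

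In the next two statements $c$ is the exponent for $R=2$.

**Corollary 2.3 (Phase space).** *Let $A$ be a classical pseudodifferential operator of order zero on $X$, with principal symbol $\sigma_A$. Assume that its kernel is supported at distance less than $\min(1,\mathrm{inj}\,X)$ from the diagonal, and lift it to $X_n$. On the event of Theorem 2.2, every normalised new eigenfunction with eigenvalue $1\le\lambda\le n^{c/2}$ satisfies*

$$\langle\phi,A\phi\rangle=\langle\sigma_A\rangle+O_A(\lambda^{-1/2}),$$

*where the mean is taken with respect to Liouville measure.*

We can also let the observable depend on the sheet. Identify $X_n$ with $F\times[n]$ up to a null set. Let $s_\lambda$ be the largest $L^\infty(X_n)$ norm of a normalised new eigenfunction with eigenvalue $\lambda$.

**Corollary 2.4 (Observables on the cover).** *Let $a\colon F\times[n]\to[0,1]$ be deterministic and measurable. For large $n$, with probability at least $1-2n^{-1/2}$, every normalised new eigenfunction with eigenvalue $\lambda\le n^c$ satisfies*

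$$\Big|\int_{X_n}a|\phi|^2-\langle a\rangle\Big|\lesssim n^{-c}+s_\lambda\sqrt{\log n}.$$

Kim and Tao [KT] show that, for bounded $\lambda$, the quantity $s_\lambda$ is at most a negative power of $n$ with probability tending to one. The whole error is then polynomially small.

### 2.2. The general $\sqrt\eta$ rule

Let $K\subset G$ be the stabiliser of $\mathrm i\in\mathbb H$, with Haar probability measure $\mathrm dk$. Put

$$\alpha_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad \nu_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.$$

Right multiplication by these matrices gives the geodesic and horocycle flows on the unit tangent bundle $SX=\Gamma\backslash G$. We give $SX$ its Haar measure of total mass $|X|$.

For $a\in C(SX)$ and $t\ge0$ define, on any $L^2_\pi$,

$$\big(\mathrm{Op}_t(a)u\big)(g\mathrm i):=\int_Ka(gk)\,u(gk\alpha_t\mathrm i)\,\mathrm dk .$$

Equivalently,

$$\langle u,\mathrm{Op}_t(a)u'\rangle=\int_{SX}a(g)\big(u(g\mathrm i),u'(g\alpha_t\mathrm i)\big)\,\mathrm dg.\tag{2.3}$$

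If $a$ is a function on $X$, then $\mathrm{Op}_0(a)$ is multiplication by $a$. The operator $\mathrm{Op}_t(1)$ averages over circles, so it multiplies a $\lambda$-eigenfunction by $\omega_\lambda(t)$. Since the geodesic flow preserves $\mathrm dg$,

$$\|\mathrm{Op}_t(a)\|\le\|a\|_\infty,\qquad \|(\mathrm{Op}_t(a)-\mathrm{Op}_{t'}(a))u\|\le|t-t'|\,\|a\|_\infty\|\nabla u\|.\tag{2.4}$$

We measure the spectral width around $\lambda\ge0$ of a unit vector $u$ in the domain of $\Delta$ by

$$\eta_\lambda(u):=\kappa_\lambda\|(\Delta-\lambda)u\|,\qquad\kappa_\lambda:=\frac{\log(2+\lambda)}{\sqrt{1+\lambda}}.$$

If $u$ is spectrally supported where $|\sqrt\Delta-\sqrt\lambda|\le\eta\le1$, then $\eta_\lambda(u)\le3\eta\log(2+\lambda)$.

**Theorem 2.5 ($\sqrt\eta$ rule for random covers).** *For every $R\ge1$ there is $c_1\in(0,1)$ such that, for large $n$, with probability at least $1-n^{-1/2}$,*

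$$|\langle u,\mathrm{Op}_t(\mathring a)u'\rangle|\lesssim\|a\|_{C^{12}}\Big(\sqrt{\eta_\lambda(u)}+\sqrt{\eta_{\lambda'}(u')}+n^{-c_1}\Big)\tag{2.5}$$

*for all $a\in C^{12}(SX)$, $t\in[0,R]$, $\lambda,\lambda'\in[0,n^{c_1}]$, and all new unit vectors $u,u'$ in the domain of $\Delta$.*

In this energy range, all new quasimodes of frequency width $o(1/\log(2+\lambda))$ therefore equidistribute over $X$. For comparison, on a fixed surface there are quasimodes of width $\epsilon/\log\lambda$ that do not equidistribute [Br].

### 2.3. Other representations and higher dimensions

Without a rate, only the following deterministic property of a sequence of representations is needed:

$$\limsup_{n\to\infty}\|\varrho_n(P)\|\le\|\pi_\infty(P)\|\qquad\text{for all }P\in\mathbb C[\Gamma].\tag{2.6}$$

**Theorem 2.6.** *Let $X=\Gamma\backslash\mathbb H^d$, $d\ge2$, be a closed connected orientable hyperbolic manifold. Let $\varrho_n$ be finite-dimensional unitary representations of $\Gamma$ satisfying (2.6), and fix $\Lambda,R>0$. Then the left side of (2.1), with the spherical function of $\mathbb H^d$, tends to zero. The convergence is uniform over $z,z'$ at distance at most $R$ and over normalised eigenfunctions $\phi,\psi\in L^2_{\varrho_n}$ with eigenvalues at most $\Lambda$.*

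Such representations exist for every closed hyperbolic $3$-manifold [MT].

### 2.4. Comparison with earlier results and further remarks

Earlier estimates that hold for every eigenfunction of a cover give upper or lower bounds on its mass. The sup-norm bounds of [KT] exclude concentration on a few sheets. Fu, Gong and Wang [FGW] bound the mass over an open subset of $X$ from below at high energy, uniformly over flat unitary bundles. Neither result determines the limiting measure. The quantum ergodicity theorems determine it only for most eigenfunctions.

**Remark 2.7.** A spectral gap and Benjamini–Schramm convergence to $\mathbb H$, the main hypotheses of [LS], do not imply (1.1). Fix a connected double cover $X'$ of $X$, and view random covers of $X'$ as covers of $X$. A real new eigenfunction of $X'$ lifts to all of them, and the density of its push-forward is fixed and has zeros.

**Remark 2.8.** We do not treat $\lambda\to\infty$ at fixed $n$, which is the Rudnick–Sarnak conjecture, or congruence covers. The exponent $c$ is small. The analogy with Wigner matrices suggests an error $n^{-1/2+\epsilon}$ at bounded energy.

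## 3. The $\sqrt\eta$ rule on the hyperbolic plane

This section is deterministic. Functions on $SX$ are viewed as left $\Gamma$-invariant functions on $G$.

**Proposition 3.1.** *Let $a\in C^4(SX)$ with $\langle a\rangle=0$, let $t\in[0,R]$, and let $\lambda,\lambda'\ge0$. For unit vectors $f,f'\in L^2(\mathbb H)$ in the domain of $\Delta$,*

$$|\langle f,\mathrm{Op}_t(a)f'\rangle|\lesssim\|a\|_{C^4}\Big(\sqrt{\eta_\lambda(f)}+\sqrt{\eta_{\lambda'}(f')}\Big).$$

The proof has two inputs. The first is Burger's quantitative form of unique ergodicity [Bu, Theorem 2]. For $b\in C(SX)$ set

$$b_S(g):=\frac1S\int_0^Sb(g\nu_s)\,\mathrm ds .$$

There is $\theta=\theta(X)>0$ such that

$$\|b_S\|_\infty\lesssim S^{-\theta}\|b\|_{C^4}\qquad\text{whenever }\langle b\rangle=0\text{ and }S\ge1.\tag{3.1}$$

The second input concerns the unitary operators

$$(U_sf)(x+\mathrm iy):=f(x+sy+\mathrm iy)$$

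on $L^2(\mathbb H)$. They do not commute with $\Delta$, but they almost fix every quasimode.

**Lemma 3.2 (Horocyclic invariance).** *For every unit vector $f\in L^2(\mathbb H)$ in the domain of $\Delta$, every $\lambda\ge0$ and every $s\in\mathbb R$,*

$$\|U_sf-f\|^2\lesssim\log^3(3+|s|)\,\eta_\lambda(f).$$

*Proof of Proposition 3.1.* For $z=x+\mathrm iy$, let $g_z\in G$ be the map $w\mapsto yw+x$. In the Iwasawa decomposition $g=g_zk$, Haar measure is the product of hyperbolic area and $\mathrm dk$. Write $k\alpha_t\mathrm i=x_k+\mathrm iy_k$, so that $|\log y_k|\le R$, and put

$$f_k(x+\mathrm iy):=f'(x+x_ky+\mathrm iy_ky).$$

Then

$$\langle f,\mathrm{Op}_t(a)f'\rangle=\int_K\mu_k\big(a(\,\cdot\,k)\big)\,\mathrm dk,\qquad \mu_k(b):=\int_{\mathbb H}b(g_z)\overline{f(z)}f_k(z)\,\frac{\mathrm dx\,\mathrm dy}{y^2}.$$

Fix $k$. The map $f'\mapsto f_k$ multiplies norms by $y_k^{1/2}$, and it sends $U_{s/y_k}f'$ to $U_sf_k$. Hence $|\mu_k(b)|\lesssim\|b\|_\infty$, and Lemma 3.2 gives

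$$\|U_sf_k-f_k\|^2\lesssim\log^3(3+|s|)\,\eta_{\lambda'}(f').$$

Since $g_z\nu_s=g_{z+sy}$, replacing $b$ by $b(\,\cdot\,\nu_s)$ in $\mu_k$ is the same as replacing $f,f_k$ by $U_{-s}f,U_{-s}f_k$. Set $\Psi:=\sqrt{\eta_\lambda(f)}+\sqrt{\eta_{\lambda'}(f')}$. By Cauchy–Schwarz, every $b\in C(SX)$ satisfies

$$\big|\mu_k\big(b-b(\,\cdot\,\nu_s)\big)\big|\lesssim\|b\|_\infty\log^{3/2}(3+|s|)\,\Psi.\tag{3.2}$$

Now take $b=a(\,\cdot\,k)$. It has mean zero, and $\|b\|_{C^4}\lesssim\|a\|_{C^4}$. By (3.1) the series

$$b=(b-b_1)+\sum_{j\ge0}\big(b_{2^j}-b_{2^{j+1}}\big)$$

converges uniformly. We bound the first term by averaging (3.2) over $s\in[0,1]$. For the others we use the identity

$$b_S-b_{2S}=\tfrac12\big(b_S-b_S(\,\cdot\,\nu_S)\big)$$

and apply (3.2) to $b_S$. Together with (3.1), this gives

$$|\mu_k(b)|\lesssim\|a\|_{C^4}\Psi\Big(1+\sum_{j\ge0}2^{-\theta j}(1+j)^{3/2}\Big)\lesssim\|a\|_{C^4}\Psi .$$

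Integration over $k$ completes the proof. ∎

*Proof of Lemma 3.2.* We may assume $f\in C_c^\infty(\mathbb H)$, since these functions form a core for $\Delta$. We may also assume $\lambda\ge1/4$. Indeed $\Delta\ge1/4$, so raising $\lambda$ to $1/4$ decreases $\|(\Delta-\lambda)f\|$, and it changes $\kappa_\lambda$ by a bounded factor. Put

$$E:=\lambda-\tfrac14,\qquad D:=\|(\Delta-\lambda)f\|,\qquad\eta:=\kappa_\lambda D .$$

If $D>1+\lambda$, then $\eta\ge\log2$ and the claim is trivial. So assume $D\le1+\lambda$.

*Step 1: Reduction to one dimension.* Take the unitary Fourier transform in $x$ and write

$$\hat f(\xi,y)=y^{1/2}w(\xi,\tau),\qquad\tau=\log(|\xi|y).$$

The map $f\mapsto w$ is an isometry into $L^2(\mathrm d\xi\,\mathrm d\tau)$, and $w(\xi,\cdot)\in C_c^\infty(\mathbb R)$ for $\xi\ne0$. Under this map $U_s$ becomes multiplication by $\exp(\mathrm is\,\mathrm{sgn}(\xi)e^\tau)$, and $(\Delta-\lambda)f$ becomes

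$$v:=-\partial_\tau^2w+(e^{2\tau}-E)w .$$

In particular $\|\partial_\tau w\|^2\le\langle f,\Delta f\rangle\le\lambda+D$. Therefore

$$m:=\|\partial_\tau w\|\,\|v\|\le\sqrt{2(1+\lambda)}\,D.\tag{3.3}$$

*Step 2: The commutator estimate.* Define

$$\rho(\tau):=\int|w|^2\,\mathrm d\xi,\qquad\rho_1(\tau):=\int|\partial_\tau w|^2\,\mathrm d\xi .$$

Direct differentiation gives

$$\partial_\tau\Big(|\partial_\tau w|^2+(E-e^{2\tau})|w|^2\Big)=-2\,\mathrm{Re}\big(\overline{\partial_\tau w}\,v\big)-2e^{2\tau}|w|^2 .$$

Integrate this over $\mathbb R$, respectively over $(-\infty,\tau]$, and then over $\xi$. We obtain

$$\int e^{2\tau}\rho\,\mathrm d\tau\le m,\qquad\rho_1(\tau)+E\rho(\tau)\le2m+e^{2\tau}\rho(\tau).$$

Consequently, for $L\ge1$ and $\tau_1\ge0$,

$$\int_{\tau_1}^\infty\rho\le me^{-2\tau_1},\qquad\int_{-L}^{\tau_1}(\rho_1+E\rho)\le m(2L+2\tau_1+1).\tag{3.4}$$

*Step 3: The mass on a half-line.* We claim that

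$$\int_{-L}^\infty\rho\lesssim L^3\eta\qquad\text{for all }L\ge1.\tag{3.5}$$

If $E\ge1$, use (3.4) with $\tau_1=\log(2+\lambda)$. By (3.3),

$$\int_{-L}^\infty\rho\lesssim\frac{Lm\log(2+\lambda)}{1+\lambda}\lesssim L\eta .$$

If $0\le E<1$, then $m\lesssim\eta$. In this case (3.4) gives $\int_0^\infty\rho\le m$ and $\int_{-L}^1\rho_1\le5mL$. For $\tau\in[-L,0]$, the fundamental theorem of calculus and Cauchy–Schwarz yield

$$\rho(\tau)\le2\int_0^1\rho+2(L+1)\int_{-L}^1\rho_1\lesssim L^2m .$$

Integrating over $[-L,0]$ proves (3.5) in this case too.

*Step 4: Conclusion.* Take $L=\log(3+|s|)$, so that $s^2e^{-2L}\le1$. By (3.5),

$$\|U_sf-f\|^2\le\int\min(4,s^2e^{2\tau})\rho\,\mathrm d\tau\le4\int_{-L}^\infty\rho+\sum_{j\ge0}e^{-2j}\int_{-L-j-1}^\infty\rho\lesssim L^3\eta.\qquad∎$$

## 4. Transfer to random covers: Proof of Theorem 2.5

For a finite sum $P=\sum_\gamma P_\gamma\otimes\gamma$ with matrix coefficients, write $\pi(P):=\sum_\gamma P_\gamma\otimes\pi(\gamma)$. Our probabilistic input is the quantitative strong convergence theorem of Magee, Puder and van Handel, in the form also used in [HMT].

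**Theorem 4.1 ([MPvH, Theorem 6.1]).** *For every finite set $\Sigma\subset\Gamma$ there are $C,p>0$ with the following property. If $P=\sum_{\gamma\in\Sigma}P_\gamma\otimes\gamma$ is self-adjoint, with $P_\gamma\in\mathbb C^{m\times m}$, and $0<\epsilon\le1$, then*

$$\mathbf P\Big(\|\pi_n(P)\|>(1+\epsilon)\|\pi_\infty(P)\|\Big)\le\frac{Cm}{n\epsilon^p}.$$

We use it to transfer positivity. Call a kernel $Q\colon\mathbb H\times\mathbb H\to\mathbb C^{2\times2}$ *admissible* if it vanishes at distances greater than $R+2$ and

$$Q(\gamma z,\gamma z')=Q(z,z')=Q(z',z)^*\qquad\text{for all }\gamma\in\Gamma .$$

Integration against $Q$ over $\mathbb H$ defines a self-adjoint operator $Q_\pi$ on $L^2_\pi\oplus L^2_\pi$ for every $\pi$.

**Lemma 4.2.** *Let $Q$ be admissible, with $\|Q\|_{C^1}\le M$ for some $M\ge1$, and suppose that $Q_{\pi_\infty}\ge0$. For $0<\epsilon\le1$, the inequality $Q_{\pi_n}\ge-\epsilon$ fails with probability $\lesssim(M/\epsilon)^{p+2}/n$, where $p=p(X,R)$.*

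*Proof.* Restriction to $F$ identifies $L^2_\pi\oplus L^2_\pi$ with $L^2(F;\mathbb C^2)\otimes V$. Under this identification

$$Q_\pi=\sum_{\gamma\in\Sigma}Q_\gamma\otimes\pi(\gamma),$$

where $Q_\gamma$ has kernel $Q(z,\gamma z')$ on $F\times F$. The finite set $\Sigma$ depends only on $X$ and $R$, and $Q_\gamma^*=Q_{\gamma^{-1}}$.

Partition $F$ into $O(\ell^{-2})$ sets of diameter at most $\ell$. Let $\Pi$ be the orthogonal projection onto functions that are constant on each set. The kernels of $Q_\gamma$ and $\Pi Q_\gamma\Pi$ differ pointwise by $O(M\ell)$. Choosing $\ell$ to be a small multiple of $\epsilon/M$, we get

$$\|Q_\pi-\Pi Q_\pi\Pi\|\le\epsilon/2\qquad\text{for every }\pi.\tag{4.1}$$

The element $P:=\sum_\gamma\Pi Q_\gamma\Pi\otimes\gamma$ is self-adjoint. Its coefficients act on the range of $\Pi$, which has dimension $m\lesssim(M/\epsilon)^2$. Since $\pi_\infty(P)$ is a compression of $Q_{\pi_\infty}$, we have $0\le\pi_\infty(P)\le M'$ for some $1\le M'\lesssim M$. Thus $\|\pi_\infty(M'-P)\|\le M'$.

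Apply Theorem 4.1 to $M'-P$ with relative error $\epsilon/(2M')$. Outside an event of the stated probability, $\|M'-\pi_n(P)\|\le M'+\epsilon/2$, and hence $\pi_n(P)\ge-\epsilon/2$. Now use (4.1). ∎

*Proof of Theorem 2.5.* Let $N:=\lceil n^{c_1}\rceil$, where $c_1:=1/(60p+150)$.

*Step 1: A positive operator of finite range.* Let $A=\mathrm{Op}_t(a)$ with $\langle a\rangle=0$ and $\|a\|_{C^4}\le1$. For $0<\delta\le1$ put

$$q_\lambda(x):=\delta+\delta^{-3}\kappa_\lambda^2(x-\lambda)^2 .$$

For non-negative numbers $r_1,r_2,r_3$ we have

$$\sqrt{r_1r_2}\,r_3\le\delta^{-3}r_1^2+\delta r_2^2+\delta r_3^2 .$$

Use this with $(r_1,r_2,r_3)=(\kappa_\lambda\|(\Delta-\lambda)f\|,\|f\|,\|f'\|)$, and again with the roles of $f$ and $f'$ exchanged. Proposition 3.1 then gives a constant $C_0$ such that

$$2|\langle f,Af'\rangle|\le C_0\|q_\lambda(\Delta)^{1/2}f\|^2+C_0\|q_{\lambda'}(\Delta)^{1/2}f'\|^2\tag{4.2}$$

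for all $f,f'\in L^2(\mathbb H)$ in the domain of $\Delta$, normalised or not.

Let $T$ be convolution with a smooth radial probability density supported in a ball of radius $\epsilon_0:=N^{-2}$, whose derivatives of order $j$ are $O_j(\epsilon_0^{-2-j})$. On every $L^2_\pi$, the operator $T$ is a self-adjoint contraction commuting with $\Delta$. It is an average of the operators $\mathrm{Op}_{t'}(1)$ with $t'\le\epsilon_0$, so (2.4) gives

$$\|Tu-u\|\le\epsilon_0\|\nabla u\|.\tag{4.3}$$

Consider

$$Q:=\begin{pmatrix}C_0\,q_\lambda(\Delta)T^2&TAT\\(TAT)^*&C_0\,q_{\lambda'}(\Delta)T^2\end{pmatrix}.\tag{4.4}$$

All factors have finite range, commute with $\Gamma$ and act componentwise. Hence (4.4) is given on every $L^2_\pi\oplus L^2_\pi$ by the same admissible kernel. Applying (4.2) to $Tf$ and $Tf'$ shows that $Q_{\pi_\infty}\ge0$.

Suppose that $\delta\ge1/N$ and $\lambda,\lambda'\le N$. The diagonal entries of the kernel then have $C^1$ norm $\lesssim N^3N^2\epsilon_0^{-7}$. The kernel of $TAT$ is $\langle T(z,\cdot),AT(z',\cdot)\rangle$, which has $C^1$ norm $\lesssim\epsilon_0^{-3}$. Therefore $\|Q\|_{C^1}\lesssim N^{19}$.

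*Step 2: The good event.* Give $SX$ a metric induced by a left-invariant metric on $G$. Let $e_1,e_2,\dots$ be an orthonormal basis of Laplace eigenfunctions for the mean-zero functions on this $3$-manifold, ordered by eigenvalue. By Weyl's law the $j$-th eigenvalue is of order $j^{2/3}$. With the Sobolev embedding $H^6\subset C^4$, this gives

$$\|e_j\|_{C^4}\lesssim j^2,\qquad\sum_jj^8|\langle e_j,a\rangle|^2\lesssim\|a\|_{C^{12}}^2 .$$

Put $a_j:=e_j/\|e_j\|_{C^4}$. By Cauchy–Schwarz, every $a\in C^{12}(SX)$ has an expansion

$$\mathring a=\sum_{j\ge1}\hat a_j\,a_j,\qquad\sum_{j\ge1}j|\hat a_j|\lesssim\|a\|_{C^{12}}.\tag{4.5}$$

Form the kernels (4.4) for all parameters

$$a\in\{a_1,\dots,a_N\},\quad\delta\in N^{-1}[N],\quad\lambda,\lambda'\in N^{-2}\mathbb Z\cap[0,N],\quad t\in N^{-2}\mathbb Z\cap[0,R].$$

There are $O(N^{10})$ of them. By Lemma 4.2 they all satisfy

$$Q_{\pi_n}\ge-1/N\tag{4.6}$$

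outside an event of probability $O(N^{20p+50}/n)=O(n^{-2/3})$. We assume (4.6) from now on.

*Step 3: Testing on quasimodes.* Let $u,u',\lambda,\lambda',t$ be as in the theorem, and put $\eta:=\eta_\lambda(u)+\eta_{\lambda'}(u')$. We claim that

$$|\langle u,\mathrm{Op}_t(a_j)u'\rangle|\lesssim\sqrt\eta+N^{-1}\qquad\text{for }j\le N.\tag{4.7}$$

Rounding $\lambda,\lambda'$ to the grid replaces $\eta$ by $O(\eta+N^{-2})$, so we may assume that they lie on the grid. By (2.4) we may also assume $\eta\le1$. Then

$$\|\nabla u\|^2=\langle u,\Delta u\rangle\le\lambda+\kappa_\lambda^{-1}\lesssim N,$$

and likewise for $u'$. By (2.4) and (4.3), we may round $t$ to the grid and replace $u,u'$ by $Tu,Tu'$ on the left side of (4.7). The cost is $O(N^{-3/2})$.

Test (4.6) on the vector $(u,\zeta u')$, with $|\zeta|=1$ chosen so that the cross term is non-positive. Since $T$ is a contraction commuting with $\Delta$, we get

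$$2|\langle Tu,\mathrm{Op}_t(a_j)Tu'\rangle|\le C_0\big(2\delta+\delta^{-3}\eta^2\big)+\frac2N .$$

Choosing $\delta$ on its grid with $\sqrt\eta\le\delta\le\sqrt\eta+1/N$ proves (4.7).

Finally, insert the expansion (4.5). The terms $j\le N$ are bounded by (4.7). The remaining terms contribute $O(\|a\|_{C^{12}}/N)$ by (2.4). This proves (2.5). ∎

## 5. Quantum unique ergodicity: Proof of Theorems 2.2 and 2.6

### 5.1. Random covers

*Proof of Theorem 2.2.* We work on the event of Theorem 2.5 and take $c:=c_1/100$. For $t\le R$ define a function on $SX$ by

$$H(g):=\big(\phi(g\mathrm i),\psi(g\alpha_t\mathrm i)\big).\tag{5.1}$$

Every pair of points at distance $t$ has the form $(g\mathrm i,g\alpha_t\mathrm i)$. By (2.3),

$$|X|\langle H\rangle=\omega_{\lambda'}(t)\langle\phi,\psi\rangle=\omega_\lambda(t)\langle\phi,\psi\rangle,$$

because $\langle\phi,\psi\rangle=0$ when $\lambda\ne\lambda'$. It therefore suffices to bound $H-\langle H\rangle$ uniformly.

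By interior elliptic regularity, a scalar solution of $\Delta f=\lambda f$ satisfies

$$|f(z)|^2+|\nabla f(z)|^2\lesssim(1+\lambda)^4\int_{B(z,1)}|f|^2 .$$

Sum this over the components of $\phi$. A unit ball meets a bounded number of translates of $F$, so $|\phi|+|\nabla\phi|\lesssim(1+\lambda)^2$ uniformly in $n$. The same holds for $\psi$. Hence $H$ has Lipschitz constant $O(n^{4c})$.

Fix $g\in SX$. Let $a\ge0$ have integral one and support in the ball of radius $\ell$ around $g$, with $\|a\|_{C^{12}}\lesssim\ell^{-15}$. Eigenfunctions have spectral width zero, so (2.3) and (2.5) give

$$|H(g)-\langle H\rangle|\le\Big|H(g)-\int aH\Big|+\Big|\int\mathring aH\Big|\lesssim\ell\,n^{4c}+\ell^{-15}n^{-c_1}.$$

For $\ell=n^{-c_1/16}$ the right side is $O(n^{-2c})$. This proves (2.1) for large $n$. Taking $z=z'$ and integrating against a function on $X$ gives (2.2). ∎

### 5.2. Strongly convergent representations

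*Proof of Theorem 2.6.* Now $G=\mathrm{SO}(d,1)^\circ$ and $K=\mathrm{SO}(d)$. We define $\mathrm{Op}_t(a)$ and $H$ by the same formulas on the frame bundle $\Gamma\backslash G$. In the half-space model, the variables $x,\xi,s$ range over $\mathbb R^{d-1}$.

Lemma 3.2 holds with the same proof. One writes $\hat f=y^{(d-1)/2}w$ and replaces $1/4$ by $(d-1)^2/4$, which leads to the same ordinary differential operator. The multiplier of $U_s$ is $e^{\mathrm is\cdot\xi y}$, and it still differs from $1$ by at most $\min(2,|s|e^\tau)$. Thus (3.2) holds as well.

The horospherical group $\{\nu_s\}$ acts uniquely ergodically on $\Gamma\backslash G$ [Ve]. Fix a smooth $a$ with $\langle a\rangle=0$, put $b=a(\,\cdot\,k)$, and let $b_S$ be the average of $b(\,\cdot\,\nu_s)$ over $s\in[0,S]^{d-1}$. Then $\|b_S\|_\infty\to0$, uniformly in $k$ by compactness of $K$. Writing $b=b_S+(b-b_S)$ and using (3.2), we obtain for every $\delta>0$ and all unit vectors $f,f'$

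$$|\langle f,\mathrm{Op}_t(a)f'\rangle|\le\frac\delta2+C_{a,\delta}\Big(\sqrt{\eta_\lambda(f)}+\sqrt{\eta_{\lambda'}(f')}\Big).$$

By Young's inequality, (4.2) therefore holds with $C_0=1$ and $q_\lambda(x)=\delta+C'_{a,\delta}(x-\lambda)^2$.

Hypothesis (2.6) says that the $\varrho_n$ induce a $*$-homomorphism from the reduced $C^*$-algebra of $\Gamma$ to the algebra of bounded matrix sequences modulo null sequences. Such a map is completely contractive, so (2.6) extends to matrix coefficients. The discretisation in Lemma 4.2 then shows that

$$Q_{\varrho_n}\ge-o(1)\tag{5.2}$$

for every fixed smooth admissible kernel with $Q_{\pi_\infty}\ge0$.

Suppose the theorem fails along a sequence $\phi_n,\psi_n,t_n$. The corresponding functions $H_n$ from (5.1) are uniformly bounded and uniformly Lipschitz, by elliptic regularity as above. Passing to a subsequence, we may assume that $H_n\to H_\infty$ uniformly, that $t_n\to t$, and that the eigenvalues tend to $\lambda,\lambda'$. The failure of the theorem means that $H_\infty$ is not constant.

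Apply (5.2) to the kernel (4.4), with a fixed smoothing radius $\epsilon_0$, and test it on $(\phi_n,\zeta_n\psi_n)$ as before. This gives

$$\limsup_{n\to\infty}|\langle T\phi_n,\mathrm{Op}_t(a)T\psi_n\rangle|\le\delta .$$

By (2.3), (2.4) and (4.3), it follows that $|\int aH_\infty|\le\delta+O_{a,\Lambda}(\epsilon_0)$. Since $\delta$ and $\epsilon_0$ are arbitrary, $H_\infty$ is orthogonal to every smooth function of mean zero. Hence it is constant, a contradiction. ∎

## Appendix A. Proofs of Corollaries 2.3–2.4

*Proof of Corollary 2.3.* Lift $A$ to $\mathbb H$. For $z\in F$ write

$$|X|\big(\phi(z),\phi(z')\big)=\Omega_z(z')+e_z(z'),\qquad\Omega_z:=\omega_\lambda(\mathrm{dist}(z,\cdot)).$$

Then

$$\langle\phi,A\phi\rangle=\frac1{|X|}\int_F\big[(A\Omega_z)(z)+(Ae_z)(z)\big].$$

The function $e_z$ solves $\Delta e_z=\lambda e_z$, and it is bounded by $n^{-c}$ on $B(z,2)$ by (2.1). Since $A$ is bounded on $H^2\subset C^0$, elliptic regularity gives

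$$|(Ae_z)(z)|\le C_A\|e_z\|_{H^2(B(z,3/2))}=O_A(\lambda n^{-c})=O_A(\lambda^{-1/2}).$$

Put $r=\sqrt{\lambda-1/4}$. The function $\Omega_z$ is the average, over unit covectors $\xi$ at $z$, of the plane waves $e^{(1/2+\mathrm ir)\beta_\xi}$. Here $\beta_\xi$ is the signed distance to a horocycle through $z$, with $\mathrm d\beta_\xi(z)=\xi$. The standard expansion of a pseudodifferential operator applied to an oscillating function gives

$$\big(Ae^{(1/2+\mathrm ir)\beta_\xi}\big)(z)=\sigma_A(z,\xi)+O_A(r^{-1}).$$

Averaging over $\xi$ and $z$ proves the claim. ∎

*Proof of Corollary 2.4.* We relabel the sheets at random, as was done for the vertices of regular graphs in [BKY]. We use the following matrix Bernstein inequality [MJCFT, Corollary 10.3]. Let $Y_{ij}$, $i,j\in[n]$, be Hermitian $m\times m$ matrices with

$$\sum_{i,j}Y_{ij}=0,\qquad\|Y_{ij}\|\le\beta,\qquad\frac1n\Big\|\sum_{i,j}Y_{ij}^2\Big\|\le\beta .$$

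Then, for uniform $\tau\in S_n$ and $0<t\le1$,

$$\mathbf P\Big(\Big\|\sum_iY_{i\tau(i)}\Big\|\ge t\Big)\le2m\,e^{-t^2/(18\beta)}.\tag{A.1}$$

Let $\tau$ be independent of $\sigma$. Since $\tau\sigma\tau^{-1}$ has the same law as $\sigma$, it suffices to prove the claim for the relabelled cover. Condition on a $\sigma$ for which (2.2) holds. On a new eigenspace with eigenvalue $\lambda\le n^c$, define Hermitian operators $C_{ij}$ by

$$\langle\phi,C_{ij}\phi\rangle=\int_Fa(z,j)|\phi_i(z)|^2 .$$

They satisfy $0\le C_{ij}\le\beta:=|X|s_\lambda^2$. After relabelling, the compression of $a$ to the eigenspace is $\sum_iC_{i\tau(i)}$.

Its mean $\bar C:=n^{-1}\sum_{i,j}C_{ij}$ is the compression of the function $n^{-1}\sum_ja(z,j)$ on $X$. Hence $0\le\bar C\le1$, and $\|\bar C-\langle a\rangle\|\le n^{-c}$ by (2.2). The matrices $Y_{ij}:=C_{ij}-\bar C/n$ satisfy the hypotheses of (A.1), because

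$$\frac1n\sum_{i,j}Y_{ij}^2\le\frac1n\sum_{i,j}C_{ij}^2\le\beta\bar C .$$

Take $t=10\sqrt{\beta\log n}$; if $t>1$, the claim is trivial for this eigenspace. Neumann bracketing on the $n$ copies of $F$ shows that the eigenspaces in question have total dimension $O(n^{1+c})$. A union bound in (A.1) therefore costs probability $O(n^{-3})$, which completes the proof. ∎
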